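\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{eg}[pro]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Algebraic integrability of planar $5$-webs of maximal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $5$-web on $(\C^2,0)$ has at most six independent abelian relations. Bol showed in 1936 that a web reaching this bound need not be dual to a plane quintic. We prove that every such web is nevertheless defined, in suitable coordinates, by five algebraic functions. This fails for rank five. We also show that a $5$-web of maximal rank whose abelian relations are not all sums of algebraic differentials is Bol's web, or is the union of an algebraizable $4$-web and the orbits of one of its infinitesimal automorphisms, or contains a parallel $4$-subweb. For arbitrary $d$, we prove that a $d$-web of maximal rank and all its abelian relations are algebraic as soon as one of its $(d-1)$-subwebs has rank zero.

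\noindent{\it 2020 Mathematics Subject Classification. --- 53A60, 14C21, 12H05.}
\end{abstract}

\maketitle

\section*{Introduction}

A regular $d$-web $\W=\F_1\boxtimes\cdots\boxtimes\F_d$ on $(\C^2,0)$ consists of $d$ pairwise transverse germs of holomorphic foliations. An \textsl{abelian relation} of $\W$ is a $d$-tuple $(\eta_i)$ of closed $1$-forms with sum zero, where $\eta_i$ vanishes on the leaves of $\F_i$. These relations form a vector space whose dimension, the \textsl{rank} of $\W$, is at most $\pi=\frac12(d-1)(d-2)$. By \textsc{Abel}'s theorem the bound is reached by the web $\W_C$ dual to a reduced plane curve $C$ of degree $d$. The webs equivalent to some $\W_C$ are called \textsl{algebraizable}.

For $d\le4$ every web of maximal rank is algebraizable; the case $d=4$ is due to S.~\textsc{Lie}. In 1936 G.~\textsc{Bol} \cite{Bol36} found a $5$-web of maximal rank which is not, namely the web $\mathcal B_5$ of the five-term relation of the dilogarithm. Such webs are called \textsl{exceptional}. S.-S.~\textsc{Chern} and P.~\textsc{Griffiths} \cite{CG81} regarded their determination as the fundamental problem of the subject. More examples are known today (\emph{see} \cite{PT05,MPP06,PP15}), but the problem is open even for $d=5$.

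A web of maximal rank is flat \cite{Mih41}, and the curvature of a global web can be studied along its discriminant. In this way J.V.~\textsc{Pereira} and L.~\textsc{Pirio} \cite{PP10} classified the exceptional webs on compact surfaces that consist of linear foliations and one further foliation. D.~\textsc{Mar\'{\i}n} and J.V.~\textsc{Pereira} \cite{MP13} produced flat webs as Legendre transforms of foliations, and S.~\textsc{Bedrouni} and D.~\textsc{Mar\'{\i}n} \cite{BM18} classified those coming from foliations of degree three. The recent theorem of G.~\textsc{Fazoli} and J.V.~\textsc{Pereira} \cite{FP26} on the Liouvillian nature of abelian relations also concerns webs given by algebraic data. Now maximality of the rank is a local analytic condition, and one may ask whether the global approach misses some exceptional webs. We show that for $d=5$ it misses none.

All statements below concern the germ of the web at a general point. We say that $\W$ is \textsl{algebraically integrable} if its foliations have non-constant first integrals $u_1,\ldots,u_d$ generating a field of transcendence degree two over $\C$. Equivalently, $\W$ is a germ of the web formed by $d$ rational fibrations on a projective surface. We say that $\W$ is \textsl{of Abel type} if moreover the $u_i$ can be chosen so that every abelian relation has the form $\sum a_i(u_i)\,\dd u_i=0$ with algebraic functions $a_i$. Algebraizable webs are of Abel type. The web $\mathcal B_5$ is algebraically integrable but not of Abel type.

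\begin{thmalph}\label{thm:A}
Every $5$-web of maximal rank on $(\C^2,0)$ is algebraically integrable.
\end{thmalph}

This is a counterpart, for $d=5$, of \textsc{Lie}'s theorem. The hypothesis on the rank cannot be weakened: Example~\ref{eg:rank5} is a $5$-web of rank five that has no algebraic model. The proof rests on a description of the webs whose abelian relations are transcendental.

\begin{thmalph}\label{thm:B}
Let $\W$ be a $5$-web of maximal rank which is not of Abel type. Then $\W$ is equivalent to one of the following webs:
\begin{enumerate}[\upshape 1.]
\item Bol's web $\mathcal B_5$;
\item $\W_C\boxtimes\F_Y$, where $C$ is a plane quartic and $\F_Y$ is the foliation defined by an infinitesimal automorphism $Y$ of $\W_C$;
\item the union of four pencils of parallel lines and a fifth foliation.
\end{enumerate}
\end{thmalph}

The webs of the second kind were studied by D.~\textsc{Mar\'{\i}n}, J.V.~\textsc{Pereira} and L.~\textsc{Pirio} \cite{MPP06}. The third kind includes the elliptic webs of \cite{PT05}. Each of the three kinds contains an algebraizable $4$-subweb, so we obtain:

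\begin{coralph}
An exceptional $5$-web with no $4$-subweb of maximal rank is of Abel type.
\end{coralph}

The first part of the argument works for any number of foliations.

\begin{thmalph}\label{thm:D}
Let $\W$ be a $d$-web of maximal rank, $d\ge5$, which is not of Abel type. Then there are a non-zero abelian relation $(\eta_i)$ and pairwise distinct constants $q_i$ such that $(q_i\eta_i)$ is again an abelian relation. In particular, a $d$-web of maximal rank having a $(d-1)$-subweb of rank zero is of Abel type.
\end{thmalph}

These results do not complete the classification for $d=5$, since we do not list the exceptional webs of Abel type. For $d\ge6$ we do not know whether Theorem~\ref{thm:A} holds.

The transcendence of the abelian relations is measured by K\"ahler differentials, as in the work of J.~\textsc{Ax} \cite{Ax71}. For a web that is not of Abel type these differentials satisfy linear relations with constant coefficients, and mixed Hodge theory turns such relations into abelian relations of the web. The contraction argument of Lemma~\ref{lem:contract} is akin to the commutator arguments behind \textsc{Goursat}'s lemma and the group configuration of model theory. The map $\tau$ of \S\ref{subsec:abel} is the Poincar\'e--Blaschke map, the function $R$ used there goes back to \textsc{Darboux}, and the recovery of the web from $\tau$ extends \textsc{Bol}'s use of \textsc{Segre}'s principal curves (\emph{see} \cite{BB38,PP15}).

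\section{Preliminaries}

\subsection{Webs of maximal rank}\label{subsec:rank}

We work on a polydisc $U$ on which $\W$ is regular. We shall replace $U$ finitely many times by a smaller polydisc, which need not contain the origin. Let $\M$ be the field of meromorphic functions on $U$, let $D_i$ be a vector field tangent to $\F_i$, and let $\M_i\subset\M$ be the field of first integrals of $\F_i$. Coordinates $(x,y)$ are chosen so that $\F_i$ is defined by $\omega_i=\dd y-p_i\,\dd x$.

We use the following known results.
\begin{enumerate}[(K1)]
\item Let $\Pi\in\M[s]$ be the polynomial of degree $<d$ with $\Pi(p_i)=\partial_xp_i+p_i\partial_yp_i$ for all $i$. If $d\ge4$, $\W$ has maximal rank and $\deg\Pi\le3$, then $\W$ is algebraizable \cite{Hen94}. For $d=4$ this is \textsc{Lie}'s theorem.
\item A $3$-web has zero curvature if and only if it has a non-zero abelian relation; it is then called hexagonal. A $5$-web whose $3$-subwebs are all hexagonal is equivalent to five pencils of lines or to $\mathcal B_5$ (\textsc{Bol}, \emph{see} \cite{BB38}).
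\item If a $k$-web $\W'$ has a transverse infinitesimal automorphism $Y$, then the rank of $\W'\boxtimes\F_Y$ exceeds that of $\W'$ by $k-1$ \cite[Theorem~1]{MPP06}.
\item For a web of maximal rank the sum of the curvatures of the $3$-subwebs vanishes \cite{Mih41}.
\end{enumerate}

The next two lemmas are classical. A web is \textsl{parallel} if it is equivalent to a union of pencils of parallel lines.

\begin{lem}\label{lem:parallel}
Assume that all the cross-ratios of the slopes of a web are constant. If the web has maximal rank, or has a hexagonal $3$-subweb, then it is parallel.
\end{lem}

\begin{proof}
The foliations are defined by forms $\omega-q_i\omega'$ with constant $q_i$. There is a unique $1$-form $\varpi$ with $\dd\omega=\varpi\wedge\omega$ and $\dd\omega'=\varpi\wedge\omega'$, and every $3$-subweb has curvature $\dd\varpi$. By (K4) or (K2), $\varpi$ is closed. Hence $\omega$ and $\omega'$ have a common integrating factor.
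\end{proof}

From now on $\W$ has maximal rank and $d\ge5$. Integrating a basis of its abelian relations gives vectors $\gamma_i\in\M_i^\pi$ with $\gamma_1+\cdots+\gamma_d=0$. Fix a non-constant $u_i\in\M_i$. Derivatives of elements of $\M_i$ are taken with respect to $u_i$. Let $V_k\subset\M^\pi$ be the $\M$-span of the vectors $\gamma_i^{(j)}$ with $1\le i\le d$ and $1\le j\le k$.

\begin{lem}\label{lem:bol}
One has $V_{d-2}=\M^\pi$. For $1\le k\le d-2$, any $d-k-1$ of the vectors $\gamma_1^{(k)},\ldots,\gamma_d^{(k)}$ form a basis of $V_k/V_{k-1}$.
\end{lem}

\begin{proof}
Applying $(\partial_x+t\partial_y)^k$ to $\sum\gamma_i=0$ gives
$\sum(t-p_i)^k(\partial_yu_i)^k\gamma_i^{(k)}\in V_{k-1}$ for all $t\in\C$. By Vandermonde, any $d-k-1$ of the $\gamma_i^{(k)}$ span $V_k/V_{k-1}$, and $V_{d-1}=V_{d-2}$. So $V_{d-2}$ is stable under differentiation, and is therefore spanned by constant vectors. The $\pi$ abelian relations being independent, $V_{d-2}=\M^\pi$. Since $\sum_{k=1}^{d-2}(d-k-1)=\pi$, the spanning sets are bases.
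\end{proof}

\subsection{K\"ahler differentials of first integrals}

Let $\Omega$ be the $\M$-vector space of K\"ahler differentials of $\M$ over $\C$. We write $\delta$ for the universal derivation and for its extension to $\bigwedge\Omega$, and keep $\dd$ for the usual differential. Elements of $\M$ are algebraically independent over $\C$ if and only if their images under $\delta$ are linearly independent. In characteristic zero, enlarging the field creates no new linear relations among differentials, so shrinking $U$ is harmless.

Meromorphic vector fields are derivations of $\M$. Let $N\subset\Omega$ be their common annihilator, so that
\[
\Omega=N\oplus\M\,\delta x\oplus\M\,\delta y .
\]
The Lie derivative $\nabla_X=\iota_X\delta$ is a flat connection on $N$. Let $\m$ be the $\C$-vector space of its horizontal elements. As for any flat connection, the map $\M\otimes_\C\m\to N$ is injective, and a finite-dimensional $\nabla$-stable subspace of $N$ has a horizontal basis once $U$ has been shrunk. An element $\beta$ of $\M\otimes_\C\m$ is a meromorphic map $z\mapsto\beta(z)$ from $U$ to a finite-dimensional subspace of $\m$. Thus linear relations among such elements can be evaluated at a general point $z$. We call $\mu\in\m$ \textsl{closed} if $\delta\mu=0$.

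For $f,u\in\M_i$ with $u$ non-constant, put $f'=\dd f/\dd u$ and
\[
\theta_u(f)=\delta f-f'\,\delta u\in N .
\]
This vanishes if and only if $f$ is algebraic over $\C(u)$. A direct computation gives
\begin{equation}\label{eq:nabla}
\nabla_X\theta_u(f)=X(u)\,\theta_u(f').
\end{equation}
Let $N_i$ be the $\M$-span of the $\theta_u(f)$, and let $\m_i=\m\cap N_i$.

\begin{lem}\label{lem:mi}
\begin{enumerate}[\upshape(i)]
\item If $i\ne j$, then $N_i\cap N_j=0$.
\item Every $\mu\in\m_i$ is a differential of a finitely generated subfield of $\M_i$.
\item If $\mu\in\m_i$, then $\delta\mu\in\bigwedge^2_\C\m_i$ after shrinking $U$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The fields $\M_i$ and $\M_j$ consist of functions of two independent variables, so they are algebraically independent over $\C$.

(ii) Write $\mu=\sum c_a\theta_u(f_a)$ with independent $\theta_u(f_a)$. By \eqref{eq:nabla} the equation $\nabla_{D_i}\mu=0$ gives $c_a\in\M_i$.

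(iii) By (ii), $\delta\mu\in\bigwedge^2(N_i\oplus\M\,\delta u)$. Since $\iota_X\delta\mu=0$ for all $X$, the form $\delta\mu$ lies in $\bigwedge^2N_i$ and is horizontal. The smallest subspace $S$ with $\delta\mu\in\bigwedge^2S$ is then finite-dimensional and $\nabla$-stable. In a horizontal basis of $S$ the coefficients of $\delta\mu$ are constant.
\end{proof}

Take for $u_i$ a non-constant component of $\gamma_i$. Let $K_i\subset\M_i$ be the field generated over $\C$ by the components of $\gamma_i$ and all their derivatives. Put $\theta_i^{(k)}=\theta_{u_i}(\gamma_i^{(k)})\in N_i^\pi$ and $\theta_i=\theta_i^{(0)}$. Let $E_i\subset N_i$ be the span of the components of all the $\theta_i^{(k)}$. It is $\nabla$-stable, and contains $\theta_u(f)$ for all $f,u\in K_i$ with $u$ non-constant.

Applying $\delta$ to $\sum\gamma_i=0$ gives $\sum\theta_i=-\sum\gamma_i'\,\delta u_i$. Projecting onto $N$, we find
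\begin{equation}\label{eq:basic}
\theta_1+\cdots+\theta_d\in V_1\otimes N .
\end{equation}

\begin{lem}\label{lem:finite}
The spaces $E_i$ are finite-dimensional. Hence, after shrinking $U$, one has $E_i=\M\otimes_\C\mathfrak a_i$ for a finite-dimensional subspace $\mathfrak a_i\subset\m_i$.
\end{lem}

\begin{proof}
Take $i=1$. Let $B$ be the space of $\M$-linear forms $\lambda$ on $\M^\pi$ with $\lambda(\theta_1)\in E_2+\cdots+E_d$. It is stable under $D_1$, because $\nabla_{D_1}\theta_1=0$. By \eqref{eq:basic} it contains the annihilator of $V_1$. It also contains the coordinate form $e$ with $e(\gamma_1)=u_1$, for which $e(\gamma_1')=1$. So $B^\perp$ is a $D_1$-stable subspace of $V_1$ not containing $\gamma_1'$.

By Lemma~\ref{lem:bol}, an element of $B^\perp$ can be written $v=c_1\gamma_1'+\sum_{j\ge4}c_j\gamma_j'$. The condition $D_1v\in V_1$ means $\sum_{j\ge4}c_jD_1(u_j)\gamma_j''\in V_1$, and the same lemma gives $c_j=0$ for $j\ge4$. Thus $B^\perp=0$. Every component $\vartheta$ of $\theta_1$ is therefore a sum $\vartheta_2+\cdots+\vartheta_d$ with $\vartheta_j\in E_j$.

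We now use \textsc{Abel}'s method of elimination. An element of $E_j$ lies in the span of finitely many elements killed by $\nabla_{D_j}$, so it is killed by a monic polynomial in $\nabla_{D_j}$ with coefficients in $\M$. Choose such an operator $Q_2$ killing $\vartheta_2$, then $Q_3$ killing $Q_2\vartheta_3$, and so on. The product $Q_d\cdots Q_2$, of order $n$ say, kills $\vartheta$. Since $D_j(u_1)\neq0$ for $j\ne1$, formula \eqref{eq:nabla} shows that $\vartheta^{(n)}$ is a combination of $\vartheta,\ldots,\vartheta^{(n-1)}$. These elements span a $\nabla$-stable space, which contains all the $\vartheta^{(k)}$.
\end{proof}

\section{Webs of maximal rank which are not of Abel type}

\subsection{From K\"ahler differentials to abelian relations}

The elements of $\m_i$ vanish as $1$-forms on $U$. Linear relations among them nevertheless produce relations among non-zero forms.

\begin{pro}\label{pro:transfer}
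Let $\Sigma$ be a finite system of equations $\sum_ac_{ka}\mu_a=0$ with $c_{ka}\in\C$, and attach to each unknown an index $i(a)\in\{1,\ldots,d\}$. Assume that $\Sigma$ has a solution in closed elements $\mu_a\in\m_{i(a)}$ with $\mu_{a_0}\ne0$. Then, after shrinking $U$, there are $\sigma\in\mathrm{Aut}(\C)$ and closed holomorphic $1$-forms $\eta_a$ on $U$ such that
\[
\eta_a\wedge\omega_{i(a)}=0,\qquad \sum_a\sigma(c_{ka})\,\eta_a=0,\qquad \eta_{a_0}\ne0 .
\]
\end{pro}

\begin{proof}
By Lemma~\ref{lem:mi}~(ii) the $\mu_a$ are defined over finitely generated fields $L_i\subset\M_i$. Choose smooth affine models $Z_i$ of the $L_i$ on which these forms are regular, and a smooth affine model $Z$ of the compositum with morphisms $Z\to Z_i$. After shrinking $U$ we get a holomorphic map $\varphi\colon U\to Z$ with Zariski dense image. Its composite with $Z\to Z_i$ is constant on the leaves of $\F_i$.

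Put $i_0=i(a_0)$. The class of $\mu_{a_0}$ in $H^1(Z_{i_0},\C)$ is non-zero. Otherwise $\mu_{a_0}=\delta g$ for some $g\in L_{i_0}$, by the algebraic de Rham theorem. As $\mu_{a_0}\in N$, we would have $\dd g=0$ on $U$, so $g\in\C$ and $\mu_{a_0}=0$.

For each $\sigma\in\mathrm{Aut}(\C)$ consider the conjugate system $\Sigma^\sigma$, with unknowns in the spaces $H^1(Z_{i(a)},\C)$ and equations in $H^1(Z,\C)$. Let $S\subset H^1(Z_{i_0},\C)$ be spanned by the $a_0$-components of all solutions of all these systems. The space $S$ is non-zero. It is stable under $\mathrm{Aut}(\C)$, hence defined over $\Q$.

Recall from \cite{Del71} that the first cohomology of a smooth variety carries a mixed Hodge structure. The subspace $F^1$ is identified with the space of logarithmic $1$-forms, and these forms are closed. There is a decomposition
\[
H^1=I^{1,0}\oplus I^{0,1}\oplus I^{1,1},\qquad I^{1,0}=F^1\cap W_1,\quad I^{0,1}=\overline{I^{1,0}},\quad I^{1,1}=F^1\cap\overline{F^1},
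\]
which is compatible with pull-backs. The three components of a solution of $\Sigma^\sigma$ are thus again solutions. Consequently $S$ is a mixed Hodge substructure, and $F^1S$ is spanned by $a_0$-components of solutions in logarithmic forms.

The substructure $S\ne0$ corresponds to a quotient $G\ne0$ of the quasi-Albanese variety of $Z_{i_0}$ (\cite{Iit76}, \cite[\S10.1]{Del74}). The morphism $Z_{i_0}\to G$ is non-constant, and $F^1S$ is the pull-back of the space of invariant forms on $G$. Since $\varphi$ has Zariski dense image, the induced map $U\to G$ is non-constant too. So some $\Sigma^\sigma$ has a solution in logarithmic forms whose $a_0$-component pulls back to a non-zero form on $U$. We take for the $\eta_a$ the pull-backs of this solution.
\end{proof}

For $q\in\C^d$ we consider the system
\begin{equation*}
\sum_{i=1}^d\mu_i=0,\qquad\sum_{i=1}^dq_i\mu_i=0,\qquad\mu_i\in\m_i. \tag{$\Sigma_q$}
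\end{equation*}

\begin{lem}\label{lem:contract}
Let $\mu$ be a solution of $(\Sigma_q)$ with $\delta\mu_i\ne0$, and let $j\ne i$. After shrinking $U$ there is a non-zero solution $\mu'$ such that $\mu'_j=0$, and $\mu'_k=0$ whenever $\mu_k=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:mi}, $\delta\mu_k\in\bigwedge^2\m_k$ for all $k$, and $\m_i\cap\m_j=0$. So there is a linear form $\xi$ on $\m$ which vanishes on $\m_j$ and satisfies $\iota_\xi\delta\mu_i\ne0$. Take $\mu'_k=\iota_\xi\delta\mu_k$.
\end{proof}

\begin{cor}\label{cor:transfer}
If $(\Sigma_q)$ has a non-zero solution $\mu$, then there are $\sigma\in\mathrm{Aut}(\C)$ and a non-zero abelian relation $(\eta_i)$ such that $\sum\sigma(q_i)\eta_i=0$, and $\eta_i=0$ whenever $\mu_i=0$.
\end{cor}

\begin{proof}
If some $\mu_i$ is not closed, apply Lemma~\ref{lem:contract} with an index $j\ne i$ for which $\mu_j\neq0$. This reduces the number of non-zero terms. After finitely many steps we reach a non-zero solution with closed terms. Apply Proposition~\ref{pro:transfer} to its non-zero terms.
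\end{proof}

\subsection{The Poincar\'e--Blaschke surface}\label{subsec:abel}

\begin{pro}\label{pro:beta}
If $\W$ is not of Abel type, then there are $\beta_i\in E_i$, not all zero, such that
\[
\sum_{i=1}^d\beta_i=\sum_{i=1}^dp_i\beta_i=0 .
\]
\end{pro}

\begin{proof}
By Lemma~\ref{lem:bol}, $V_{d-3}$ is a hyperplane of $\M^\pi$. Let $\tau$ be an equation of it, normalized so that one of its coordinates is $1$. Suppose first that some $\tau(\theta_i^{(m)})$ with $1\le m\le d-4$ is non-zero, and take $m$ minimal. Applying $\nabla_X^m$ to \eqref{eq:basic}, with $X=\partial_x+t\partial_y$, gives
\[
\sum_i(t-p_i)^m(\partial_yu_i)^m\,\theta_i^{(m)}\in V_{m+1}\otimes N+\sum_i\sum_{1\le k<m}\M\,\theta_i^{(k)} .
\]
The form $\tau$ kills the right-hand side. Comparing the coefficients of $t^m$ and $t^{m-1}$, we see that the elements $\beta_i=(\partial_yu_i)^m\tau(\theta_i^{(m)})$ have the required properties.

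Suppose now that $\tau(\theta_i^{(k)})=0$ for all $i$ and $1\le k\le d-4$. We show in three steps that $\W$ is of Abel type.

\smallskip
\noindent\textbf{\textit{1.}} \textsl{The surface $\tau$ is algebraic.} For $1\le k\le d-4$, applying $\delta$ to $\tau(\gamma_i^{(k)})=0$ gives
\[
(\delta\tau)(\gamma_i^{(k)})=-\tau(\theta_i^{(k)})-\tau(\gamma_i^{(k+1)})\,\delta u_i=0 .
\]
So $\delta\tau$ vanishes on $V_{d-4}$, which has codimension $3$. In view of the normalization of $\tau$, the components of $\delta\tau$ span a space of dimension at most $2$. Hence the coordinates of $\tau$ generate a field of transcendence degree at most $2$.

The derivatives of $\tau$ of order $j\le d-3$ vanish on $V_{d-3-j}$, and
\[
(X_1\cdots X_j\tau)(\gamma_i^{(d-2-j)})=(-1)^jX_1(u_i)\cdots X_j(u_i)\,\tau(\gamma_i^{(d-2)}),
\]
where $\tau(\gamma_i^{(d-2)})\ne0$ for every $i$. By counting dimensions, the derivatives of order at most $j$ span the annihilator of $V_{d-3-j}$. For $j=1$ this shows that $\tau$ has generic rank $2$. We may therefore choose as coordinates $x,y$ two generic linear combinations of the coordinates of $\tau$. Let $\Bbbk\subset\M$ be the field of elements algebraic over $\C(x,y)$. It contains the coordinates of $\tau$ and is stable under $\partial_x$ and $\partial_y$. Taking $j=d-4$, we see that $V_1$ is defined over $\Bbbk$.

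\smallskip
\noindent\textbf{\textit{2.}} \textsl{The slopes are algebraic.} If $\deg\Pi\le3$, then $\W$ is algebraizable by (K1) and we are done. Assume that $n=\deg\Pi\ge4$. Write $\dd\gamma_i=r_i\,\omega_i$ and $m_j=\sum p_i^jr_i$. Then $m_0=m_1=0$, and $m_2,\ldots,m_{d-1}$ form a basis of $V_1$. Let $s$ be an indeterminate, and put
\[
D=\partial_x+s\partial_y,\qquad\Phi=\prod_i(s-p_i),\qquad R=\sum_i\frac{r_i}{s-p_i},\qquad W=\Phi R .
\]
Expanding $(\Phi(s)-\Phi(p_i))/(s-p_i)$ in powers of $p_i$ gives $W=\sum_{j=2}^{d-1}\Phi_j(s)\,m_j$, where $\Phi_j$ is monic of degree $d-1-j$.

The forms $r_i\omega_i$ are closed, that is, $\partial_xr_i+\partial_y(p_ir_i)=0$. Together with $\sum r_i=0$ this gives $DR=\sum_i\Pi(p_i)\,r_i/(s-p_i)^2$. Therefore
\[
DR+\Pi\,\partial_sR+(\partial_s\Pi)R=G,\qquad
G:=\sum_i\frac{\Pi(p_i)-\Pi(s)-(p_i-s)\,\partial_s\Pi(s)}{(p_i-s)^2}\;r_i .
\]
The fraction is a polynomial in $(s,p_i)$, of degree $n-2$ in $p_i$. So $G$ is a non-zero combination of $m_2,\ldots,m_{n-2}$, with polynomial coefficients. As $n-2\le d-3$, it involves neither $m_{d-2}$ nor $m_{d-1}$. On the other hand, the coefficient of $m_{d-2}\wedge m_{d-1}$ in $W\wedge\partial_sW$ is $-1$. It follows that
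\begin{equation}\label{eq:wedge}
W\wedge\partial_sW\wedge DW=\Phi\cdot W\wedge\partial_sW\wedge G\ne0 .
\end{equation}

The map $v\mapsto Dv\bmod V_1$ is $\M(s)$-linear from $V_1\otimes\M(s)$ onto $(V_2/V_1)\otimes\M(s)$. Its kernel is a line, which is defined over $\Bbbk(s)$ and contains $W$. Let $v\in\Bbbk[s]^\pi$ be a generator with coprime entries. The entries of $W$ are coprime as well, because $\Phi_{d-1}=1$. So $v=hW$ with $h\in\M^*$. By \eqref{eq:wedge}, $v\wedge\partial_sv\wedge Dv$ is a non-zero polynomial with coefficients in $\Bbbk$ that vanishes at each $p_i$. Hence $p_i\in\Bbbk$. Since $W(p_i)=\partial_s\Phi(p_i)\,r_i$, we also get $hr_i\in\Bbbk^\pi$.

\smallskip
\noindent\textbf{\textit{3.}} \textsl{The abelian relations are algebraic.} The ratios of the components of $r_i$ belong to $\Bbbk\cap\M_i$. One of them is non-constant, since $\gamma_i'$ and $\gamma_i''$ are independent. Take it as a new first integral $u_i$. If $\rho_i$ is a non-zero component of $\dd\gamma_i/\dd u_i$, then $h\rho_i\in\Bbbk$. So $\theta_{u_i}(\rho_i)/\rho_i$ is the projection of $-\delta h/h$ onto $N$. This projection lies in every $N_i$, and is therefore zero. Thus $\rho_i$ is algebraic over $\C(u_i)$, and $\W$ is of Abel type.
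\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Evaluate the $\beta_i$ at a general point $z$. We get a non-zero solution of $(\Sigma_{p(z)})$, where $p=(p_1,\ldots,p_d)$. Corollary~\ref{cor:transfer} provides the abelian relation $(\eta_i)$, with $q_i=\sigma(p_i(z))$. For each $j$, the forms $(q_i-q_j)\eta_i$ give a non-zero abelian relation of the subweb obtained by removing $\F_j$.
\end{proof}

\section{Exceptional $5$-webs}

In this section $\W$ is an exceptional $5$-web. For $q\in\C^5$ with distinct entries, let $\chi_j(q)$ be the cross-ratio of the four entries other than $q_j$. We write $\chi_j$ for the function $\chi_j(p)$ on $U$. If two of the $\chi_j$ were constant, all would be, and $\W$ would be parallel by Lemma~\ref{lem:parallel}. So at most one of them is constant.

Let $(\eta_i)=(\rho_i\omega_i)$ be a non-zero abelian relation with $\sum q_i\eta_i=0$, where the $q_i$ are distinct. Then the vector $(\rho_i)$ is in the kernel of the $4\times5$ matrix with rows $(1)$, $(p_i)$, $(q_i)$, $(p_iq_i)$. Let $C_j(q,p)$ be the signed minor obtained by deleting the $j$-th column. It vanishes exactly where $\chi_j=\chi_j(q)$. The matrix thus has rank $4$, and
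\begin{equation}\label{eq:minors}
\eta_i=h\,C_i(q,p)\,\omega_i\quad\text{for some }h\in\M^*.
\end{equation}
In particular, $\eta_j=0$ is possible only if $\chi_j$ is constant.

\begin{lem}\label{lem:closed}
If $q$ has distinct entries, then the terms of every solution of $(\Sigma_q)$ are closed.
\end{lem}

\begin{proof}
Suppose that $\delta\mu_i\ne0$, and choose $j\ne i$ with $\chi_j$ non-constant. Lemma~\ref{lem:contract} and Corollary~\ref{cor:transfer} give an abelian relation as above with $\eta_j=0$. This contradicts \eqref{eq:minors}.
\end{proof}

\subsection{Case of a web which is not of Abel type}

Assume that $\W$ is not of Abel type. Let $\mathcal Q$ be the set of $q\in\C^5$ for which $(\Sigma_q)$ has a non-zero solution in $\mathfrak a_1\times\cdots\times\mathfrak a_5$. It is Zariski closed, by Lemma~\ref{lem:finite}. It contains $p(z)$ for general $z$, by Proposition~\ref{pro:beta}. It is also stable under the M\"obius transformations $q_i\mapsto(aq_i+b)/(cq_i+e)$ wherever these are defined, as one sees on replacing $\mu_i$ by $(cq_i+e)\mu_i$.

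\begin{lem}\label{lem:hex}
If $\mathcal Q$ contains a point $q$ with $q_j=q_k$ whose three other entries differ from $q_j$, then the three foliations other than $\F_j$ and $\F_k$ form a hexagonal web.
\end{lem}

\begin{proof}
Let $(\eta_i)$ be given by Corollary~\ref{cor:transfer}. It has at least three non-zero terms. So the forms $\sigma(q_i-q_j)\eta_i$ give a non-zero abelian relation of this $3$-subweb.
\end{proof}

We distinguish three cases according to the behaviour of the cross-ratios.

\begin{pro}\label{pro:cases}
\begin{enumerate}[\upshape 1.]
\item If two of the $\chi_j$ are functionally independent, then $\W$ is equivalent to $\mathcal B_5$.
\item If the $\chi_j$ are all non-constant and are functions of a single function $w$, then $\W$ is equivalent to a web $\W_C\boxtimes\F_Y$ as in Theorem~\ref{thm:B}, and is algebraically integrable.
\item If one of the $\chi_j$ is constant, then $\W$ contains a parallel $4$-subweb.
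\end{enumerate}
\end{pro}

\begin{proof}
\textbf{\textit{1.}} Here $\mathcal Q$ contains an open set, so $\mathcal Q=\C^5$. By Lemma~\ref{lem:hex} all the $3$-subwebs are hexagonal. A union of pencils of lines is algebraizable, so (K2) gives $\mathcal B_5$.

\smallskip
\noindent\textbf{\textit{3.}} Say that $\chi_5$ is constant, and fix $q_1,\ldots,q_4$ with this cross-ratio. As $\chi_1$ is not constant, $\mathcal Q$ contains $(q_1,\ldots,q_4,t)$ for infinitely many $t$, hence for $t=q_1$. So $\F_2\boxtimes\F_3\boxtimes\F_4$ is hexagonal, and $\F_1\boxtimes\cdots\boxtimes\F_4$ is parallel by Lemma~\ref{lem:parallel}.

\smallskip
\noindent\textbf{\textit{2.}} Let $X$ be a vector field tangent to the level curves of $w$. Number the foliations so that $X$ is generically transverse to $\F_1,\ldots,\F_4$. Choose seven points of $\mathcal Q$ with distinct entries at which $\chi_5$ takes values in $\Q(\sqrt{-1})$ that are pairwise non-conjugate. Corollary~\ref{cor:transfer} gives non-zero abelian relations $\eta^0,\ldots,\eta^6$ and points $q^0,\ldots,q^6$ with distinct entries, such that $\sum_iq_i^n\eta_i^n=0$ and the numbers $\chi_5(q^n)$ are pairwise distinct. By \eqref{eq:minors} all the forms $\eta_i^n$ are non-zero, and
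\[
f_i^n:=\frac{\eta_i^n}{\eta_i^0}=H_n\,\frac{C_i(q^n,p)}{C_i(q^0,p)}\in\M_i
\]
for some $H_n\in\M^*$. The quotient of minors is unchanged when a M\"obius transformation is applied to $p$, so it is a function of $w$. Hence the closed forms $a_i^n=\dd f_i^n/f_i^n$ satisfy
\begin{equation}\label{eq:aX}
a_1^n(X)=a_2^n(X)=a_3^n(X)=a_4^n(X).
\end{equation}

We claim that $a_1^m=a_1^{m'}$ for some $m\ne m'$. This is clear if all the $a_1^n$ vanish. Otherwise fix $n$ with $a_1^n\ne0$. By \eqref{eq:aX} the ratio $e_m=a_1^m/a_1^n=a_2^m/a_2^n$ lies in $\M_1\cap\M_2=\C$. So $\eta_1^m$ is a constant multiple of $(f_1^n)^{e_m}\eta_1^0$. The seven forms $\eta_1^m$ are linearly dependent, because the rank is $6$. Two of the exponents $e_m$ must then coincide, which proves the claim.

Write $\eta,\eta',q,q'$ for $\eta^m,\eta^{m'},q^m,q^{m'}$. By \eqref{eq:aX} we have $\eta_i'=c_i\eta_i$ with $c_i\in\C^*$ for $i\le4$. The forms $\eta_1,\ldots,\eta_4$ satisfy the two relations
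\[
\sum_{i\le4}(q_i-q_5)\eta_i=0,\qquad\sum_{i\le4}c_i(q_i'-q_5')\eta_i=0 .
\]
If these relations were independent, the four forms would span a plane over $\C$, and $\chi_5$ would be constant. So, after rescaling $\eta'$,
\[
\zeta_i:=(q_i-q_5)\eta_i=(q_i'-q_5')\eta_i'\qquad(i\le4).
\]
It follows that $\sum_{i\le4}b_i\zeta_i$ is a multiple of $\omega_5$ for each of the three vectors
\[
b=(1,1,1,1),\qquad b=\Big(\frac1{q_i-q_5}\Big)_{i\le4},\qquad b=\Big(\frac1{q_i'-q_5'}\Big)_{i\le4}.
\]
These vectors are independent, since $\chi_5(q)\ne\chi_5(q')$. We can therefore normalize a vector field $Y$ tangent to $\F_5$ so that the four functions $\zeta_i(Y)$ are non-zero constants. The $\zeta_i$ are closed, so $Y$ preserves them. Thus $Y$ is a transverse infinitesimal automorphism of $\F_1\boxtimes\cdots\boxtimes\F_4$, and $\F_5=\F_Y$.

By (K3) this $4$-subweb has rank $3$, and by (K1) it is equivalent to some $\W_C$. Its cross-ratio $\chi_5$ is a non-constant algebraic function on the plane of $\W_C$, and it is invariant under $Y$. So $\chi_5$ is an algebraic first integral of $\F_5$.
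\end{proof}

Theorem~\ref{thm:B} follows from Proposition~\ref{pro:cases}, since a web of maximal rank that is not of Abel type is exceptional.

\subsection{Case of a parallel $4$-subweb}

\begin{pro}\label{pro:parallel}
An exceptional $5$-web containing a parallel $4$-subweb is algebraically integrable.
\end{pro}

\begin{proof}
Choose coordinates in which $p_1,\ldots,p_4$ are constant. For $i\le4$ put $\ell_i=y-p_ix$ and $c_i=\prod_{j\le4,\,j\ne i}(p_i-p_j)^{-1}$. Throughout the proof, sums over $i$ run from $1$ to $4$. The abelian relations of the parallel subweb are spanned by the differentials of
\[
\sum c_i\ell_i=0,\qquad\sum c_ip_i\ell_i=0,\qquad\sum c_i\ell_i^2=0 .
\]
In particular $\ell_i\in K_i$. The three remaining abelian relations can be written
\[
g=g_1+g_2+g_3+g_4,\qquad g\in K_5^3,\quad g_i\in K_i^3,
\]
where the components of $\dd g$ are linearly independent over $\C$. Let $u\in K_5$ be the ratio of the second component of $\dd g$ to the first. We differentiate $g$ with respect to $u$, and $g_i$ with respect to $\ell_i$. Then $g'=\rho\cdot(1,u,a)$ with $\rho,a\in K_5$, and $g',g'',g'''$ form a basis of $\M^3$.

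If $\F_5$ has a non-constant polynomial first integral, there is nothing to prove. We assume that it has none.

\smallskip
\noindent\textbf{\textit{1.}} Let $\mathfrak b\subset\m$ be spanned by the terms of all relations $\mu_1+\cdots+\mu_4=0$ with closed $\mu_i\in\m_i$. We claim that
\begin{equation}\label{eq:b}
\mathfrak b\cap\m_5=0 .
\end{equation}
A non-zero element of this intersection is closed. It can be written $\mu=\sum_k\mu_k^{k}$, where $\mu_i^{k}\in\m_i$ is closed and $\sum_i\mu_i^{k}=0$ for $k=1,\ldots,4$. Apply Proposition~\ref{pro:transfer} to this system, whose coefficients are rational. We obtain a non-zero closed form defining $\F_5$ which is a sum of terms of abelian relations of the parallel subweb. Such a form has a polynomial primitive, contrary to our assumption.

\smallskip
\noindent\textbf{\textit{2.}} Put $\epsilon=\delta u-\partial_xu\,\delta x-\partial_yu\,\delta y\in N$. Applying $\delta$ to $g=\sum g_i$ and projecting onto $N$ gives $\sum\theta_{\ell_i}(g_i)=\theta_u(g)+g'\epsilon$. We apply $\nabla$ to this equality. With $\vartheta_i=\theta_{\ell_i}(g_i')\in E_i^3$ and $\vartheta_5=\theta_u(g')\in E_5^3$, it becomes
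\begin{equation}\label{eq:main}
\sum\vartheta_i\,\dd\ell_i=(\vartheta_5+g''\epsilon)\,\dd u+g'\,\nabla\epsilon .
\end{equation}
Let $\lambda=\det(g',g'',\,\cdot\,)$. Then $\sum\lambda(\vartheta_i)\,\dd\ell_i=\lambda(\vartheta_5)\,\dd u$. So at a general point $z$ the elements
\[
\beta_i=\lambda(\vartheta_i)\quad(i\le4),\qquad\beta_5=-\partial_yu\;\lambda(\vartheta_5)
\]
give a solution of $(\Sigma_{p(z)})$. Its terms are closed, by Lemma~\ref{lem:closed}. Since $\sum(p_i-p_5(z))\beta_i(z)=0$, we have $\beta_i(z)\in\mathfrak b$ for $i\le4$. Hence $\beta_5(z)\in\mathfrak b\cap\m_5=0$.

Now $\lambda(\vartheta_5)=\rho^3\,\theta_u(a)$. So $\theta_u(a)=0$, and
\[
\vartheta_5=g'\psi,\qquad\text{where }\psi=\theta_u(\rho)/\rho\in E_5 .
\]

\smallskip
\noindent\textbf{\textit{3.}} Let $\mathfrak T$ be the space of pairs $t=(t_x,t_y)\in\m^2$ such that $\ell_i(t):=t_y-p_it_x$ lies in $\mathfrak a_i$ for all $i\le4$. The solutions of $\sum\mu_i=\sum p_i\mu_i=0$ with $\mu_i\in\mathfrak a_i$ are the quadruples $(c_i\ell_i(t))$ with $t\in\mathfrak T$. By Lemma~\ref{lem:closed}, applied with $\mu_5=0$, the elements $t_x$ and $t_y$ belong to $\mathfrak b$.

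Each map $t\mapsto\ell_i(t)$ is injective on $\mathfrak T$. Indeed, if $\ell_i(t)=0$, the three other $\ell_j(t)$ are proportional, hence zero by Lemma~\ref{lem:mi}~(i). Let $t^1,\ldots,t^r$ be a basis of $\mathfrak T$. Since $\m_1\cap\m_2=0$, the $2r$ elements $t_x^\nu,t_y^\nu$ are linearly independent.

As $\beta_5=0$, we have $\lambda(\vartheta_i)\in\M\otimes\ell_i(\mathfrak T)$. Apply $\nabla_{D_i}$ twice. This operator kills $\vartheta_i$, and $\lambda,\lambda',\lambda''$ are independent because their determinant is $\pm\det(g',g'',g''')^2$. We conclude that
\[
\vartheta_i=\sum_{\nu=1}^rn_i^\nu\,\ell_i(t^\nu)\qquad\text{with }n_i^\nu\in\M_i^3 .
\]
Decompose \eqref{eq:main} in the basis $g',g'',g'''$. The $g''$-component shows that
\[
\epsilon=\sum_\nu(\epsilon^\nu_x\,t^\nu_x+\epsilon^\nu_y\,t^\nu_y)\qquad\text{with }\epsilon_x^\nu,\epsilon_y^\nu\in\M .
\]
The $g'$-component then shows that $\psi\in\M\otimes\mathfrak b$, so $\psi=0$ by \eqref{eq:b}. Equation \eqref{eq:main} now reduces to
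\begin{equation}\label{eq:sym}
\sum_in_i^\nu\,\partial_v\ell_i\,\partial_{v'}\ell_i=\partial_{v'}(g'\,\epsilon_v^\nu)\qquad\text{for }v,v'\in\{x,y\}\text{ and }1\le\nu\le r .
\end{equation}

\smallskip
\noindent\textbf{\textit{4.}} The left-hand side of \eqref{eq:sym} is symmetric in $v$ and $v'$. Put $\epsilon^\nu=\epsilon_x^\nu\,\dd x+\epsilon_y^\nu\,\dd y$. Since $g'$ and $g''$ are independent, the symmetry gives $\epsilon^\nu\wedge\dd u=0$ and $\dd\epsilon^\nu=0$. Thus $\epsilon^\nu=\alpha_\nu\,\dd u$ with $\alpha_\nu\in\M_5$.

Let $\tilde g$ be a primitive of $\alpha_\nu\,\dd g$. By \eqref{eq:sym} its Hessian is $\sum n_i^\nu\,\dd\ell_i^2$, so $\tilde g$ is a sum of functions of $\ell_1,\ldots,\ell_4$. In other words, the components of $\dd\tilde g$ are fifth terms of abelian relations of $\W$. Therefore $\alpha_\nu g'=Ag'$ for a constant matrix $A$. Being an eigenvalue of $A$, the function $\alpha_\nu$ is constant.

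Put $T=\sum_\nu\alpha_\nu t^\nu\in\mathfrak T$. By the definition of $\epsilon$,
\begin{equation}\label{eq:du}
\delta u=\partial_xu\,(\delta x+T_x)+\partial_yu\,(\delta y+T_y).
\end{equation}
The Hessian of $\tilde g$ is also $\alpha_\nu\sum g_i''\,\dd\ell_i^2$. The only linear relation among the four squares $\dd\ell_i^2$ has coefficients $c_i$. So $(n_i^\nu-\alpha_\nu g_i'')/c_i$ does not depend on $i$. It is a function of each $\ell_i$, hence constant. This means that $\vartheta_i-g_i''\,\ell_i(T)$ is horizontal. Applying $\nabla$ once more gives $\theta_{\ell_i}(g_i'')=g_i'''\,\ell_i(T)$, that is,
\begin{equation}\label{eq:dg}
\delta g_i''=g_i'''\,\big((\delta y+T_y)-p_i(\delta x+T_x)\big).
\end{equation}

By Lemma~\ref{lem:bol} we have $g_i'''\ne0$, so some component of $g_i''$ is a non-constant first integral of $\F_i$. By \eqref{eq:du} and \eqref{eq:dg}, the K\"ahler differentials of these four functions and of $u$ lie in the plane spanned by $\delta x+T_x$ and $\delta y+T_y$. The five functions thus generate a field of transcendence degree two.
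\end{proof}

Webs of Abel type and $\mathcal B_5$ are algebraically integrable. Theorem~\ref{thm:A} therefore follows from Propositions~\ref{pro:cases} and~\ref{pro:parallel}.

\smallskip
The following example shows that Theorem~\ref{thm:A} does not extend to rank five.

\begin{eg}\label{eg:rank5}
Let $\W$ be the $5$-web with first integrals $x$, $y$, $x+y$, $x/y$ and $v=e^x+e^y$. It has the linear abelian relation, and four more given by
\[
\log\frac xy=\log x-\log y,\qquad\log\Big(1+\frac xy\Big)=\log(x+y)-\log y,
\]
\[
v=e^x+e^y,\qquad v^2=e^{2x}+e^{2y}+2e^{x+y}.
\]
Suppose that $\W$ is equivalent to a germ of a web on a projective surface. The cross-ratios of its slopes are algebraic functions on this surface, hence so are $a=y/x$ and $b=e^{y-x}$. Since $\partial_x$ is tangent to one of the foliations, the quotient $\partial_xa/\partial_xb=y/(x^2b)$ is algebraic as well. Then $x$, $y$ and $e^{y-x}$ lie in a field of transcendence degree two, which is absurd. By Theorem~\ref{thm:A} the rank of $\W$ is exactly five.
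\end{eg}

Exceptional $5$-webs of Abel type do exist, for instance the web with first integrals $x$, $y$, $x+y$, $x-y$, $x^2+y^2$ (\emph{see} \cite{PP10}). They live on projective surfaces, where the study of the curvature along the discriminant is available.

\begin{prob}
Classify the exceptional $5$-webs of Abel type. Does each of them contain a $4$-subweb of maximal rank?
\end{prob}

\begin{prob}
Is every $d$-web of maximal rank algebraically integrable when $d\ge6$?
\end{prob}

By Theorem~\ref{thm:D}, every $(d-1)$-subweb of a counterexample would carry a non-zero abelian relation.

\begin{thebibliography}{MPP06}

\bibitem[Ax71]{Ax71} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[BB38]{BB38} W.~Blaschke and G.~Bol, \emph{Geometrie der Gewebe}, Springer, Berlin, 1938.

\bibitem[BM18]{BM18} S.~Bedrouni and D.~Mar\'{\i}n, \emph{Classification of foliations of degree three on $\mathbb P^2_\C$ with a flat Legendre transform}, arXiv:1803.08526.

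\bibitem[Bol36]{Bol36} G.~Bol, \emph{\"Uber ein bemerkenswertes F\"unfgewebe in der Ebene}, Abh. Math. Sem. Univ. Hamburg \textbf{11} (1936), 387--393.

\bibitem[CG81]{CG81} S.-S.~Chern and P.~Griffiths, \emph{Corrections and addenda to our paper: ``Abel's theorem and webs''}, Jahresber. Deutsch. Math.-Verein. \textbf{83} (1981), 78--83.

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[Del74]{Del74} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[FP26]{FP26} G.~Fazoli and J.V.~Pereira, \emph{Abelian relations are Liouvillian}, arXiv:2609.21007.

\bibitem[Hen94]{Hen94} A.~H\'enaut, \emph{Caract\'erisation des tissus de $\C^2$ dont le rang est maximal et qui sont lin\'earisables}, Compositio Math. \textbf{94} (1994), 247--268.

\bibitem[Iit76]{Iit76} S.~Iitaka, \emph{Logarithmic forms of algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{23} (1976), 525--544.

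\bibitem[Mih41]{Mih41} N.~Mih\u{a}ileanu, \emph{Sur les tissus plans de premi\`ere esp\`ece}, Bull. Math. Soc. Roum. Sci. \textbf{43} (1941), 23--26.

\bibitem[MP13]{MP13} D.~Mar\'{\i}n and J.V.~Pereira, \emph{Rigid flat webs on the projective plane}, Asian J. Math. \textbf{17} (2013), 163--191.

\bibitem[MPP06]{MPP06} D.~Mar\'{\i}n, J.V.~Pereira and L.~Pirio, \emph{On planar webs with infinitesimal automorphisms}, in Inspired by S.~S.~Chern, World Scientific, 2006, 351--364; arXiv:math/0605066.

\bibitem[PP10]{PP10} J.V.~Pereira and L.~Pirio, \emph{The classification of exceptional CDQL webs on compact complex surfaces}, Int. Math. Res. Not. (2010), 2169--2282; arXiv:0806.3290.

\bibitem[PP15]{PP15} J.V.~Pereira and L.~Pirio, \emph{An invitation to web geometry}, IMPA Monographs 2, Springer, 2015; arXiv:1107.0595.

\bibitem[PT05]{PT05} L.~Pirio and J.-M.~Tr\'epreau, \emph{Tissus plans exceptionnels et fonctions th\^eta}, Ann. Inst. Fourier \textbf{55} (2005), 2209--2237.

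\end{thebibliography}

\end{document}
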